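\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title{The exponent $7/8$ in the Furstenberg--S\'ark\"ozy theorem\\ for quadratics with distinct roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D(h(\N),X)$ be the largest size of a subset of $[1,X]\cap\N$ with no nonzero difference in $h(\N)$. We prove that
\[
D(h(\N),X)\ll_{h,\epsilon}X^{7/8+\epsilon}
\]
for every intersective quadratic $h$ with distinct roots. This covers the differences $n^2-1$ and the triangular numbers. The only power saving in the literature for these polynomials has an extremely small exponent. Our main tool is a variant of the arithmetic level-$d$ inequality which applies to sets of polynomially small density and is sharp up to divisor functions. The method does not apply to $h(n)=n^2$.
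\end{abstract}

\tableofcontents

\section{Introduction}

Given $F\subseteq\Z$ and $X\ge1$, put
\[
D(F,X):=\max\bigl\{|A|:\ A\subseteq[1,X]\cap\N,\ (A-A)\cap F\subseteq\{0\}\bigr\}.
\]
Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} showed that $D(F,X)=o(X)$ when $F$ is the set of squares. By work of Kamae and Mend\`es France \cite{KM}, the same holds for $F=h(\N)$ whenever the nonconstant polynomial $h\in\Z[x]$ is \emph{intersective}, that is, has a root modulo every positive integer. Lucier \cite{Luc} made this quantitative. For intersective quadratics, Hamel, Lyall and Rice \cite{HLR} obtained
\[
D(h(\N),X)\ll_h X(\log X)^{-c\log\log\log\log X}.
\]

Green and Sawhney \cite{GS} introduced an arithmetic level-$d$ inequality and used it to save a factor $\exp(-c\sqrt{\log X})$ for the squares. Adajar et al.\ \cite{Ada} carried their method over to every intersective polynomial, proving
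\[
D(h(\N),X)\ll_{h,\mu}X\exp\bigl(-c_{h,\mu}(\log X)^{\mu}\bigr)\qquad(0<\mu<1/2).
\]
Two preprints of OpenAI \cite{OAI1,OAI2} then gave
\[
D(h(\N),X)\ll_h X^{1-c_k},\qquad k=\deg h.
\]
The exponents produced by that method are minute. For the squares, the exponent in \cite{OAI1} is a small constant divided by $(24!)^{161}$. For cubes, Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} obtained the bound $X^{59/60+\epsilon}$ by using the oddness of $n^3$. We know of no exponent of comparable size in the literature for a quadratic in one variable.

In this paper we supply one for every intersective quadratic without a double root.

\begin{thm}\label{main}
Let $h\in\Z[x]$ be an intersective quadratic with nonzero discriminant. For every $\epsilon>0$,
\[
D(h(\N),X)\ll_{h,\epsilon}X^{7/8+\epsilon}.
\]
\end{thm}

Examples are $x^2-1$, $x^2+x$ and $(2x+1)(3x+1)$. Replacing a set by its dilate by $2$ gives the same bound for the triangular numbers, and for the $m$-gonal numbers whenever $m\ge5$.

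The main ingredient is the following inequality. Like the inequality of Green and Sawhney, it says that a set with no density increment on a residue class has little Fourier mass at rationals of small denominator.

\begin{thm}\label{level}
Let $X\in\N$, $0<\rho\le1$ and $\delta\ge X^{-\rho/(4-\rho)}$. Suppose that $A\subseteq[1,X]\cap\N$ satisfies
\begin{equation}\label{spread}
|\{x\in A:x\equiv r\ (\mathrm{mod}\ d)\}|\le\delta Xd^{\rho-1}\qquad(1\le d\le X,\ r\in\Z).
\end{equation}
Let $T:=\max_{n\le X}\tau(n)$, where $\tau$ is the divisor function. Then, for every $f:A\to\mathbb C$ and every $1\le Q\le X^{1/2}$,
\[
\sum_{q\le Q}\ \sum_{\substack{u\bmod q\\(u,q)=1}}\Bigl|\sum_{x\in A}f(x)e\Bigl(-\frac{ux}q\Bigr)\Bigr|^2\le3T^3Q^{\rho}\delta X\sum_{x\in A}|f(x)|^2.
\]
\end{thm}

The important feature is that the hypothesis and the conclusion have the same exponent $\rho$. This cannot be improved: take $f=\1_A$, where $A$ is a union of about $p^{1-\rho}$ residue classes modulo a prime $p=Q\le X^{1/4}$, and take $\delta\asymp p^{-\rho}$. Since complete quadratic sums have size $q^{-1/2}$, we may take $\rho$ close to $1/2$. The density increments we obtain are therefore almost as large as the square root of the modulus.

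To prove Theorem \ref{level}, we square a trigonometric polynomial, sort pairs of denominators by their greatest common divisor, and bound the best constant by a multiple of its own square root. Self-improving inequalities of this general shape are familiar from Heath-Brown's work on large values \cite{HB}. Higher moments of sums over rationals were brought into the Furstenberg--S\'ark\"ozy problem by Bloom and Maynard \cite{BM}.

Because of the factor $T^3$, Theorem \ref{level} only disposes of denominators larger than a small power of $X$. We treat the smaller denominators by positivity. Modulo a large prime $p$, about a quarter of the residues $t$ have the property that both $t$ and $-t$ are values of $h$. A weight supported on these residues has real complete sums, and extra mass at $t=0$ makes the sums nonnegative. Local positivity of this kind goes back to Ruzsa \cite{Ruz} and Matolcsi--Ruzsa \cite{MR}. The assembly of the local weights into one truncated, signed weight follows Green \cite{Gre} and, most closely, \cite{FLMMR}, from which we also take the archimedean weight.

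Our result stops short of the central case, and we prove nothing new about the squares. If $p\equiv3\pmod4$, then no nonzero $t$ has both $t$ and $-t$ square modulo $p$, so our weights do not exist. Fan and Lott \cite{FL} have shown that positivity alone cannot give a power saving for the squares, for which Krachun \cite{Kra} has the lower bound $X^{0.7527}$. Nor do we determine the true exponent for any polynomial in Theorem \ref{main}. The greedy algorithm gives $D(h(\N),X)\gg_hX^{1/2}$, so a large gap remains.

\section{Notation}
\begin{itemize}
\item The symbols $O$, $\ll$, $\gg$ and $\asymp$ have their usual meanings. Implied constants are absolute unless subscripts indicate otherwise.
\item We put $[X]:=[1,X]\cap\N$ and $e(t):=e^{2\pi it}$. The distance from $t$ to $\Z$ is $\|t\|_{\mathbb T}$.
\item For $A\subseteq\Z$, we put $A(d,r):=\{x\in A:x\equiv r\pmod d\}$.
\item For finitely supported $f:\Z\to\mathbb C$, we put $\widehat f(\theta):=\sum_nf(n)e(-n\theta)$.
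\item If $G:\Z\to\mathbb C$ is periodic, then $\E_nG(n)$ is its mean over a period, and $\|G\|^2:=\E_n|G(n)|^2$.
\item A star on a sum over $u\bmod q$ restricts it to $(u,q)=1$.
\end{itemize}

\section{An overview of the proof}

\noindent\textbf{Section \ref{sec:poly}.} We reduce to quadratics of discriminant $1$. This class is preserved on passing to an arithmetic progression, at the cost of a larger leading coefficient.

\smallskip\noindent\textbf{Section \ref{sec:iter}.} We state the density increment, Proposition \ref{increment}, and deduce Theorem \ref{main} from it.

\smallskip\noindent\textbf{Section \ref{sec:level}.} We prove Theorem \ref{level}. The only outside input is the large sieve.

\smallskip\noindent\textbf{Section \ref{sec:weights}.} We construct a weight whose complete sums are nonnegative for small denominators and have nearly square-root cancellation for all denominators.

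\smallskip\noindent\textbf{Section \ref{sec:expsum}.} We evaluate the weighted exponential sum on the whole circle, keeping track of the leading coefficient.

\smallskip\noindent\textbf{Section \ref{sec:proof}.} We prove Proposition \ref{increment}. The frequencies near $0$ give a positive main term, and the other small denominators contribute nonnegatively. If there is no density increment, the remaining denominators contribute too little to cancel the main term.

\section{Intersective quadratics}\label{sec:poly}

For a quadratic $g\in\Z[x]$ with positive leading coefficient, let
\[
V(g):=\{g(n):n\in\Z,\ g(n)>0,\ g'(n)>0\}.
\]
We call $g(x)=ax^2+bx+c\in\Z[x]$ \emph{normalized} if $a>0$ and $b^2-4ac=1$. In that case
\begin{equation}\label{disc}
g'(x)^2=1+4ag(x).
\end{equation}
The polynomials in the next lemma are a special case of Lucier's auxiliary polynomials \cite{Luc}.

\begin{lem}[Inheritance]\label{inherit}
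Let $g$ be normalized with leading coefficient $a$, and let $d\in\N$. There is a normalized $g_d$ with leading coefficient $ad$ such that $d\cdot V(g_d)\subseteq V(g)$.
\end{lem}

\begin{proof}
We first check that $g$ has a root modulo each prime $p$. If $p\mid a$, then $p\nmid b$ and $g$ is linear modulo $p$. If $p\nmid2a$, then $(1-b)/(2a)$ is a root. If $p=2\nmid a$, then $4ac=b^2-1$ is divisible by $8$, so $0$ is a root. By \eqref{disc}, every root modulo $p$ is simple. Hensel's lemma and the Chinese Remainder Theorem therefore give $r\in\Z$ with $d\mid g(r)$. Put
\[
g_d(x):=\frac{g(r+dx)}d=adx^2+g'(r)x+\frac{g(r)}d.
\]
This has discriminant $1$ by \eqref{disc}. The inclusion follows from $g_d'(x)=g'(r+dx)$.
\end{proof}

\begin{lem}\label{reduce}
Let $h$ be as in Theorem \ref{main}. There are $m\in\N$ and a normalized $g$ with even leading coefficient such that $D(h(\N),X)\le mD(V(g),X)$ for all $X\ge1$.
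\end{lem}

\begin{proof}
Difference sets are symmetric, so we may assume that the leading coefficient $a$ of $h$ is positive. The discriminant of $h$ equals $h'(n)^2-4ah(n)$ for every $n$. By intersectivity it is a square modulo every positive integer, and hence equals $s^2$ for some $s\in\N$.

Choose $r$ with $s^2\mid h(r)$. Then $s\mid h'(r)$, so $k(x):=h(r+sx)/s^2$ is normalized, and $s^2\cdot V(k)\subseteq V(h)$. The set $V(h)\setminus h(\N)$ is finite. Let $\ell$ be a positive even integer exceeding all of its elements, and put $g:=k_\ell$ and $m:=s^2\ell$. Then $m\cdot V(g)\subseteq h(\N)$. The lemma follows by splitting a set into residue classes modulo $m$ and rescaling each class.
\end{proof}

\section{The iteration argument}\label{sec:iter}

Sections \ref{sec:level}--\ref{sec:proof} establish the following density increment.

\begin{prop}\label{increment}
Let $0<\eta<1/10$, put $\rho:=1/2-\eta$, and let $X\in\N$ be sufficiently large in terms of $\eta$. Let $g$ be normalized with even leading coefficient $a$. Suppose that $A\subseteq[X]$ has size $\alpha X$, that $(A-A)\cap V(g)=\emptyset$, and that
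\begin{equation}\label{alphalarge}
\alpha\ge X^{-\rho/4},\qquad\alpha\ge a^{3/4}X^{-1/4+\eta}.
\end{equation}
Then $|A(d,r)|>\alpha Xd^{\rho-1}$ for some $d\in[X]$ and $r\in\Z$.
\end{prop}

Rather than apply the proposition repeatedly, we pass at once to a residue class on which no further increment is possible.

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{increment}]
We may assume that $\epsilon<1/8$. Put $\eta:=\epsilon/4$ and $\rho:=1/2-\eta$. Let $g$ be given by Lemma \ref{reduce}, and let $a_0$ be its leading coefficient. Suppose for a contradiction that $N\in\N$ is large in terms of $g$ and $\epsilon$, and that $A_0\subseteq[N]$ satisfies
\[
|A_0|\ge N^{7/8+\epsilon},\qquad(A_0-A_0)\cap V(g)=\emptyset.
\]
Choose integers $1\le r\le d\le N$ maximizing $d^{1-\rho}|A_0(d,r)|$, and put
\[
X:=\lceil N/d\rceil,\qquad A:=\{y\in[X]:r+d(y-1)\in A_0\},\qquad\alpha:=|A|/X.
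\]
By Lemma \ref{inherit}, $A$ has no difference in $V(g_d)$. The leading coefficient $a=a_0d$ of $g_d$ is even.

We now verify \eqref{alphalarge}. Comparison with the modulus $1$ gives $|A|=|A_0(d,r)|\ge d^{\rho-1}|A_0|$. Since $X\le2N/d$ and $d\le N$,
\begin{equation}\label{gain}
\alpha\ge\tfrac12N^{-1/8+4\eta}d^{1/2-\eta}\ge N^{-1/8+2\eta}d^{1/2}.
\end{equation}
As $\alpha\le1$, this forces $d\le N^{1/4}$, so $X\ge N^{3/4}$ is large. Using $N/d\le X\le N$ and \eqref{gain}, we find that
\[
X^{-\rho/4}\le(d/N)^{1/8}N^{\eta}\le\alpha
\]
and
\[
a^{3/4}X^{-1/4+\eta}\le a_0^{3/4}dN^{-1/4+\eta}\le dN^{-1/4+4\eta}\le\alpha^2\le\alpha.
\]

Proposition \ref{increment} now gives $d'\in[X]$ and $r'\in\Z$ such that
\[
|A(d',r')|>(d')^{\rho-1}|A|\ge X^{\rho-1}X^{1-\rho/4}\ge1.
\]
The set $A(d',r')$ corresponds to $A_0(dd',r'')$ for some $r''\in[dd']$. It has at least two elements, so $dd'\le N$. But then
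\[
(dd')^{1-\rho}|A_0(dd',r'')|>d^{1-\rho}|A_0(d,r)|
\]
contradicts the choice of $d$ and $r$.
\end{proof}

\section{The level-$d$ inequality at polynomial density}\label{sec:level}

Say that a function on $\Z$ has \emph{denominator} $q$ if it is a linear combination of the characters $m\mapsto e(um/q)$ with $(u,q)=1$. Functions with different denominators are orthogonal with respect to $\E$. We use two further properties.
\begin{enumerate}
\item[(a)] If $F$ has denominator $q$ and $k\mid q$, then $m\mapsto F(s+km)$ has denominator $q/k$ for every $s\in\Z$.
\item[(b)] If $F_1,F_2$ have coprime denominators $q_1,q_2$, then $F_1\overline{F_2}$ has denominator $q_1q_2$, and $\|F_1\overline{F_2}\|=\|F_1\|\|F_2\|$.
\end{enumerate}
The first is immediate, and the second is the Chinese Remainder Theorem.

For real $Q\ge1$, let $\mathcal V_Q$ be the span of the functions with denominator at most $Q$. The dual form of the large sieve \cite{MV} states that, if $J$ is a finite set of consecutive integers and $G\in\mathcal V_Q$, then
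\begin{equation}\label{largesieve}
\sum_{m\in J}|G(m)|^2\le(|J|+Q^2)\|G\|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{level}]
Call a pair $(d,Q)$ \emph{admissible} if $d\in[X]$, $Q\ge1$ and
\[
dQ^2\le X\max\bigl(1,\delta(dQ)^\rho\bigr).
\]
Let $K$ be the least nonnegative number such that
\begin{equation}\label{Kdef}
\sum_{m:\ r+dm\in A}|G(m)|^2\le K\delta Xd^{\rho-1}Q^{\rho}\|G\|^2
\end{equation}
for all admissible $(d,Q)$, all $r\in\Z$ and all $G\in\mathcal V_Q$. The admissible values of $Q$ are bounded and $|G(m)|\le Q\|G\|$, so $K$ is finite. We claim that
\begin{equation}\label{selfbound}
K\le\max\bigl(3,K^{1/2}T^{3/2}\bigr).
\end{equation}
To prove this, fix $d,Q,r,G$ as above.

\medskip\noindent\emph{Case 1: $\delta(dQ)^\rho\ge1$.}
The integers $m$ in \eqref{Kdef} lie among at most $2X/d$ consecutive integers, and admissibility gives $Q^2\le\delta(dQ)^\rho X/d$. By \eqref{largesieve}, the left side of \eqref{Kdef} is at most
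\[
3\delta(dQ)^\rho\frac Xd\|G\|^2=3\delta Xd^{\rho-1}Q^\rho\|G\|^2.
\]

\medskip\noindent\emph{Case 2: $\delta(dQ)^\rho<1$.}
Here $dQ<\delta^{-1/\rho}\le X^{1/(4-\rho)}$, and in particular $Q^2\le X$. For each $k\in[Q]$, the pair $(dk,(Q/k)^2)$ is admissible. Indeed, $dk\le X$ and
\[
\frac{dk(Q/k)^4}{\bigl(dk(Q/k)^2\bigr)^{\rho}}=d^{1-\rho}Q^{4-2\rho}k^{\rho-3}\le(dQ)^{4-2\rho}\le X^{1-\rho/(4-\rho)}\le\delta X.
\]

Write $G=\sum_{q\le Q}G_q$, where $G_q$ has denominator $q$. For $k\mid q$ and $0\le s<k$, put $G_{q,k,s}(m):=G_q(s+km)$. Define
\[
H_{k,s}:=\sum_{\substack{q,q'\le Q\\(q,q')=k}}G_{q,k,s}\overline{G_{q',k,s}}.
\]
Expanding the square and sorting the pairs $q,q'$ by their greatest common divisor gives
\begin{equation}\label{expand}
\sum_{m:\ r+dm\in A}|G(m)|^2=\sum_{k\le Q}\ \sum_{0\le s<k}\ \sum_{m:\ r+ds+dkm\in A}H_{k,s}(m).
\end{equation}

By (a) and (b), the term of $H_{k,s}$ indexed by $q,q'$ has denominator $qq'/k^2$ and norm $\|G_{q,k,s}\|\|G_{q',k,s}\|$. Thus $H_{k,s}\in\mathcal V_{(Q/k)^2}$. At most $T$ terms share any one denominator. Orthogonality and Cauchy--Schwarz therefore give
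\[
\|H_{k,s}\|\le T^{1/2}\sum_{\substack{q\le Q\\k\mid q}}\|G_{q,k,s}\|^2.
\]
Since $k^{-1}\sum_{0\le s<k}\|G_{q,k,s}\|^2=\|G_q\|^2$, it follows that
\begin{equation}\label{Hsum}
\sum_{k\le Q}\frac1k\sum_{0\le s<k}\|H_{k,s}\|\le T^{1/2}\sum_{q\le Q}\tau(q)\|G_q\|^2\le T^{3/2}\|G\|^2.
\end{equation}

By \eqref{spread}, the innermost sum in \eqref{expand} has at most $\delta X(dk)^{\rho-1}$ terms. Apply Cauchy--Schwarz to it, followed by \eqref{Kdef} for the pair $(dk,(Q/k)^2)$. Its absolute value is then at most
\[
K^{1/2}\delta X(dk)^{\rho-1}(Q/k)^{\rho}\|H_{k,s}\|=K^{1/2}\delta Xd^{\rho-1}Q^\rho\cdot\frac{\|H_{k,s}\|}k.
\]
Together with \eqref{Hsum}, this bounds \eqref{expand} by $K^{1/2}T^{3/2}\delta Xd^{\rho-1}Q^\rho\|G\|^2$.

\medskip
The two cases prove \eqref{selfbound}, and hence $K\le\max(3,T^3)\le3T^3$.

Finally, let $f$ and $Q$ be as in the theorem, and extend $f$ by zero to $\Z$. The pair $(1,Q)$ is admissible. Put
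\[
G(m):=\sum_{q\le Q}\ \sumstar_{u\bmod q}\widehat f(u/q)e(um/q).
\]
Then $\|G\|^2$ is the quantity to be bounded, and \eqref{Kdef} gives
\[
\|G\|^2=\sum_{m\in A}f(m)\overline{G(m)}\le\Bigl(\sum_{m\in A}|f(m)|^2\Bigr)^{1/2}\bigl(K\delta XQ^\rho\bigr)^{1/2}\|G\|.
\]
The theorem follows.
\end{proof}

\section{The symmetric weights}\label{sec:weights}

From now on, $g(x)=ax^2+bx+c$ is normalized and $a$ is even. In particular, every prime not dividing $a$ is odd.

\begin{lem}[Local weights]\label{local}
For each prime $p\nmid a$ there is a $p$-periodic function $W_p:\Z\to[0,\infty)$ of mean $1$ with the following property. If $p\nmid v$, then
\[
B(v,p^j):=\E_nW_p(n)e\bigl(vg(n)/p^j\bigr)
\]
lies in $[0,14p^{-1/2}]$ when $j=1$ and vanishes when $j\ge2$.
\end{lem}

\begin{proof}
Let $\chi$ be the Legendre symbol modulo $p$, and put
\[
E:=\{t\in\Z/p\Z:\chi(1+4at)=\chi(1-4at)=1\}.
\]
Then $0\in E$ and $E=-E$. Writing $s=4at$, we have
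\[
4\cdot\1_E(t)=1+\chi(1+s)+\chi(1-s)+\chi(1-s^2),
\]
except at $s=\pm1$, where the two sides differ by at most $2$. Gauss sums have absolute value $\sqrt p$, and Weil's bound \cite{Weil} gives $|\sum_{s\bmod p}\chi(1-s^2)e(vs/p)|\le2\sqrt p$ for $p\nmid v$. Hence
\begin{equation}\label{Ehat}
\Bigl|4\sum_{t\in E}e(vt/p)\Bigr|\le4\sqrt p+4\le7\sqrt p\qquad(p\nmid v).
\end{equation}
This sum is real because $E=-E$. Also $\sum_{s\bmod p}\chi(1-s^2)=-\chi(-1)$, so $4|E|\ge p-5$.

Put
\[
\kappa:=4\cdot\1_E+7\sqrt p\,\1_{\{0\}},\qquad\Sigma:=\sum_{t\bmod p}\kappa(t),\qquad W_p(n):=\frac{p\,\kappa(g(n))}{2\Sigma}.
\]
Note that $\Sigma\ge p$. By \eqref{disc}, the congruence $g(n)\equiv t\pmod p$ is equivalent to $(2an+b)^2\equiv1+4at\pmod p$. For $t\in E$ it therefore has exactly two solutions, and $p\nmid g'(n)$ at both. Consequently, for every integer $v$,
\[
\E_nW_p(n)e\bigl(vg(n)/p\bigr)=\frac1\Sigma\sum_{t\bmod p}\kappa(t)e(vt/p).
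\]
This equals $1$ when $v=0$. By \eqref{Ehat}, it lies in $[0,14p^{-1/2}]$ when $p\nmid v$.

For $j\ge2$, replacing $n$ by $n+p^{j-1}y$ multiplies the summand in $B(v,p^j)$ by $e(vg'(n)y/p)$. Since $p\nmid g'(n)$ on the support of $W_p$, averaging over $y\bmod p$ shows that $B(v,p^j)=0$.
\end{proof}

We also need the following standard fact about quadratic Gauss sums.

\begin{lem}\label{gauss}
Let $(u,q)=1$, put $D:=(2a,q)$, and write
\[
e\bigl(ug(n)/q\bigr)=\sum_{k\bmod q}\gamma_ke(kn/q).
\]
Then $|\gamma_k|^2=D/q$ for $k$ in one residue class modulo $D$, and $\gamma_k=0$ for all other $k$.
\end{lem}

\begin{proof}
Expanding the square and differencing gives
\[
|\gamma_k|^2=\frac1q\sum_{\substack{j\bmod q\\q\mid2aj}}e\Bigl(\frac{u(aj^2+bj)}q\Bigr)e\Bigl(-\frac{kj}q\Bigr).
\]
The variable $j$ runs over the subgroup of order $D$, on which the first factor is a character. The second factor is its conjugate for exactly one class of $k$ modulo $D$.
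\end{proof}

For $R\ge1$, define the real-valued weight
\[
w_R(n):=\sum_{\substack{\ell\le R,\ (\ell,a)=1\\\ell\text{ squarefree}}}\ \prod_{p\mid\ell}\bigl(W_p(n)-1\bigr).
\]
Every Fourier coefficient of $W_p-1$ has absolute value at most $1$. Therefore
\begin{equation}\label{wexpand}
w_R(n)=\sum_\xi c_\xi e(\xi n),\qquad\sum_\xi|c_\xi|\le R^2,
\end{equation}
where $\xi$ runs over the rationals in $[0,1)$ with denominator at most $R$.

\begin{lem}[Complete sums]\label{complete}
For $(u,q)=1$, put $\mathfrak S(u,q):=\E_nw_R(n)e(ug(n)/q)$. Then $\mathfrak S(0,1)=1$ and
\[
|\mathfrak S(u,q)|\le\tau(q)^4q^{-1/2}.
\]
If $q\le R$, then $\mathfrak S(u,q)$ is real and nonnegative.
\end{lem}

\begin{proof}
Write $u/q\equiv\sum_{p^j\Vert q}v_p/p^j\pmod1$ with $p\nmid v_p$, and put $C_p:=\E_ne(v_pg(n)/p^j)$. By the Chinese Remainder Theorem, the contribution of each $\ell$ to $\mathfrak S(u,q)$ is a product of local means. It vanishes unless $\ell\mid q$, since $W_p-1$ has mean zero. In particular, $\mathfrak S(0,1)=1$.

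Suppose that a prime $p$ divides both $q$ and $a$. Then $p\nmid b$, and the identity
\[
g(x)-g(y)=(x-y)\bigl(a(x+y)+b\bigr)
\]
shows that $g$ permutes $\Z/p^j\Z$. Thus $C_p=0$. Since $p$ divides none of the integers $\ell$, we get $\mathfrak S(u,q)=0$.

Now suppose that $(q,a)=1$, and put $B_p:=B(v_p,p^j)$. Then
\[
\mathfrak S(u,q)=\sum_{\substack{\ell\mid q,\ \ell\le R\\\ell\text{ squarefree}}}\ \prod_{p\mid\ell}(B_p-C_p)\prod_{p\mid q,\ p\nmid\ell}C_p.
\]
Lemma \ref{gauss} gives $|C_p|=p^{-j/2}$, and Lemma \ref{local} gives $0\le B_p\le14p^{-j/2}$. Hence
\[
|\mathfrak S(u,q)|\le\prod_{p\mid q}\bigl(B_p+2|C_p|\bigr)\le q^{-1/2}\prod_{p\mid q}16\le\tau(q)^4q^{-1/2}.
\]
If $q\le R$, the restriction $\ell\le R$ is vacuous, and $\mathfrak S(u,q)=\prod_{p\mid q}B_p\ge0$.
\end{proof}

\section{The exponential sum estimate}\label{sec:expsum}

Let $X\ge2$, and suppose that $a,R\le X$. Put
\[
M:=(X/a)^{1/2},\qquad Q_1:=12RaM.
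\]
Let $x_0$ be the larger root of $g$, and define $x_1>x_0$ by $g(x_1)=X$. Put
\[
\phi(x):=\frac{g'(x)}X\Bigl(1-\frac{g(x)}X\Bigr)\1_{(x_0,x_1)}(x).
\]
By \eqref{disc}, we have $0<g'(x)\le3aM$ on $(x_0,x_1)$. On that interval $\phi$ is a product of two monotone functions, so its supremum and its total variation are $O(1/M)$. The substitution $y=g(x)/X$ gives
\[
\int_\R\phi(x)e(\beta g(x))\,dx=I(\beta X),\qquad\text{where }I(t):=\int_0^1(1-y)e(ty)\,dy.
\]
In particular, $\sum_n\phi(n)\ll1$. Direct computation shows that
\begin{equation}\label{Ibounds}
\Re I(t)=\frac12\Bigl(\frac{\sin\pi t}{\pi t}\Bigr)^2,\qquad|I(t)|\ll\frac1{1+|t|}.
\end{equation}
The exponential sum we need is
\[
S(\theta):=\sum_{n\in\Z}\phi(n)w_R(n)e(\theta g(n)).
\]

We use two classical estimates for a real function $F$ with a continuous monotone derivative on a bounded interval $J$. If $\|F'\|_{\mathbb T}\ge\lambda>0$ on $J$, then the Kusmin--Landau inequality \cite[Theorem 2.1]{GK} gives
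\begin{equation}\label{KL}
\sum_{n\in J}e(F(n))\ll1/\lambda.
\end{equation}
If $|F'|\le1/2$ on $J$, then \cite[Lemma 4.8]{Tit} gives
\begin{equation}\label{vdC}
\sum_{n\in J}e(F(n))=\int_Je(F(x))\,dx+O(1).
\end{equation}

\begin{lem}\label{expsum}
Let $\theta=u/q+\beta$, where $(u,q)=1$, $1\le q\le Q_1$ and $|\beta|\le1/(qQ_1)$. Then
\[
S(\theta)=\mathfrak S(u,q)I(\beta X)+O\bigl(R^{5/2}a^{3/4}X^{-1/4}\log X\bigr).
\]
\end{lem}

\begin{proof}
Note that $(a/M)^{1/2}=a^{3/4}X^{-1/4}$. By \eqref{wexpand}, it suffices to show that
\begin{equation}\label{onexi}
\sum_n\phi(n)e\bigl(\theta g(n)+\xi n\bigr)=I(\beta X)\,\E_ne\Bigl(\frac{ug(n)}q+\xi n\Bigr)+O\Bigl(\Bigl(\frac{Ra}M\Bigr)^{1/2}\log X\Bigr)
\end{equation}
for each rational $\xi$ with denominator at most $R$. In the notation of Lemma \ref{gauss}, the left side equals
\[
\sum_{k\bmod q}\gamma_kU\Bigl(\frac kq+\xi\Bigr),\qquad\text{where }U(\lambda):=\sum_n\phi(n)e\bigl(\beta g(n)+\lambda n\bigr).
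\]
On the support of $\phi$ we have $|\beta g'(x)|\le1/(4qR)$.

At most one $k\bmod q$ has $k/q+\xi\in\Z$. The mean on the right of \eqref{onexi} equals $\gamma_k$ if there is such a $k$, and is zero otherwise. By \eqref{vdC} and partial summation, $U(0)=I(\beta X)+O(1/M)$. This accounts for the main term.

For every other $k$, the number $\lambda=k/q+\xi$ satisfies $\|\lambda\|_{\mathbb T}\ge1/(qR)$. Hence $\|\beta g'(x)+\lambda\|_{\mathbb T}\ge\frac34\|\lambda\|_{\mathbb T}$ on the support of $\phi$. By \eqref{KL}, partial summation and the trivial bound,
\[
U(\lambda)\ll\min\Bigl(1,\frac1{M\|\lambda\|_{\mathbb T}}\Bigr).
\]
The values of $\lambda$ with $\gamma_k\ne0$ are $D/q$-separated modulo $1$, so at most two of them have $\|\lambda\|_{\mathbb T}<D/q$. Since $D\le2a$, these contribute
\[
\ll\Bigl(\frac Dq\Bigr)^{1/2}\min\Bigl(1,\frac{qR}M\Bigr)\le\Bigl(\frac{DR}M\Bigr)^{1/2}\ll\Bigl(\frac{Ra}M\Bigr)^{1/2}.
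\]
Since $q\le12RaM\le12X^2$, the remaining values contribute
\[
\ll\Bigl(\frac Dq\Bigr)^{1/2}\frac{q\log(2q)}{DM}\le\frac{q^{1/2}\log(2q)}M\ll\Bigl(\frac{Ra}M\Bigr)^{1/2}\log X.
\]
This proves \eqref{onexi}.
\end{proof}

\section{The density increment}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{increment}]
In this proof, implied constants may depend on $\eta$. The notation $o(\cdot)$ refers to $X\to\infty$ with $\eta$ fixed, uniformly in $g$ and $A$.

Suppose that the conclusion fails. Then \eqref{spread} holds with $\delta=\alpha$. Since $\alpha\ge X^{-\rho/4}\ge X^{-\rho/(4-\rho)}$, we may apply Theorem \ref{level} to $f(x)=e(-\beta x)$. This gives
\begin{equation}\label{mass}
\sum_{q\le Q}\ \sumstar_{u\bmod q}\Bigl|\widehat{\1_A}\Bigl(\frac uq+\beta\Bigr)\Bigr|^2\le3T^3Q^{1/2-\eta}\alpha^2X^2
\end{equation}
for all $\beta\in\R$ and $1\le Q\le X^{1/2}$.

Put $R:=X^{\eta/5}$. From \eqref{alphalarge} and $\alpha\le1$ we get $a\le X^{1/3}$. Thus Section \ref{sec:expsum} applies, and $Q_1\le X$ for large $X$. If $\phi(n)\ne0$, then $g(n)\in V(g)$, so $g(n)\notin A-A$. By orthogonality,
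\begin{equation}\label{zero}
\int_{\R/\Z}|\widehat{\1_A}(\theta)|^2S(\theta)\,d\theta=0.
\end{equation}

For each $\theta$, let $q\le Q_1$ be the least positive integer with $\|q\theta\|_{\mathbb T}\le1/Q_1$. It exists by Dirichlet's theorem. Write $\theta=u/q+\beta$ with $|\beta|\le1/(qQ_1)$. The minimality of $q$ gives $(u,q)=1$. By \eqref{alphalarge}, the error term in Lemma \ref{expsum} is $O(\alpha X^{-\eta/2}\log X)=o(\alpha)$. Since $\int|\widehat{\1_A}|^2=\alpha X$, taking real parts in \eqref{zero} gives
\begin{equation}\label{small}
\int_{\R/\Z}|\widehat{\1_A}(\theta)|^2\,\Re\bigl(\mathfrak S(u,q)I(\beta X)\bigr)\,d\theta=o(\alpha^2X).
\end{equation}
We split this integral according to the size of $q$. By Lemma \ref{complete} and the divisor bound, $\mathfrak S(u,q)\ll q^{-1/2+\eta/2}$.

\medskip\noindent\emph{The range $q\le R$.}
The integrand is nonnegative, by Lemma \ref{complete} and \eqref{Ibounds}. For $|\theta|\le1/(10X)$ we have $q=1$ and $\beta=\theta$. For these $\theta$ we also have $|\widehat{\1_A}(\theta)|\ge\alpha X/2$ and $\Re I(\theta X)\ge1/4$. This range therefore contributes at least $\alpha^2X/80$.

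\medskip\noindent\emph{The range $R<q\le X^{1/4}$.}
Splitting into dyadic ranges and applying \eqref{mass}, we obtain, uniformly in $\beta$,
\[
\sum_{R<q\le X^{1/4}}q^{-1/2+\eta/2}\sumstar_{u\bmod q}\Bigl|\widehat{\1_A}\Bigl(\frac uq+\beta\Bigr)\Bigr|^2\ll T^3\alpha^2X^2\sum_{j\ge0}(2^jR)^{-\eta/2}\ll T^3R^{-\eta/2}\alpha^2X^2.
\]
By \eqref{Ibounds}, $\int_{-1/2}^{1/2}|I(\beta X)|\,d\beta\ll X^{-1}\log X$. Since $T=X^{o(1)}$, this range contributes
\[
O\bigl(T^3X^{-\eta^2/10}\alpha^2X\log X\bigr)=o(\alpha^2X).
\]

\medskip\noindent\emph{The range $q>X^{1/4}$.}
Here \eqref{alphalarge} gives
\[
\mathfrak S(u,q)\ll X^{-1/8+\eta/8}=X^{-\rho/4-\eta/8}=o(\alpha).
\]
By Parseval, this range also contributes $o(\alpha^2X)$.

\medskip
The left side of \eqref{small} is therefore at least $(1/80-o(1))\alpha^2X$, which is a contradiction for large $X$. This proves Proposition \ref{increment}, and with it Theorem \ref{main}.
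\end{proof}

\end{document}
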